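\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar{\partial}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\R}{\mathcal{R}}

\begin{document}
\title[Bi-spinors and pluriclosed threefolds]{Bi-spinors and the Fino--Vezzoni conjecture for threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Fino--Vezzoni conjecture in complex dimension three: a compact complex threefold which carries a pluriclosed metric and a balanced metric is K\"ahler. We also prove that a compact threefold is K\"ahler if it carries a pluriclosed metric whose torsion 3-form is exact. In particular, both complex structures of a compact untwisted generalized K\"ahler (GK) 6-manifold are K\"ahler. In higher dimensions we show that exact torsion forces the manifold to be balanced, and that both results hold under a lower bound for Monge--Amp\`ere volumes. The main tool is an index inequality which comes from viewing differential forms as bi-spinors.
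\end{abstract}
\maketitle

\section{Introduction}

Two ways of weakening the K\"ahler condition play a central role in Hermitian geometry. A metric $\omega$ on a complex $n$-fold is \emph{pluriclosed} if $\partial\bar\partial\omega=0$, and \emph{balanced} if $d\omega^{n-1}=0$. The first condition says that the torsion 3-form $H$ of the Bismut connection is closed, and it holds for both Hermitian structures underlying a GK manifold. A single metric with both properties is K\"ahler \cite{AI}. A. Fino and L. Vezzoni \cite{FV1,FV2} conjectured that the two properties are incompatible even for \emph{different} metrics: a compact complex manifold with a pluriclosed metric and a balanced metric should be K\"ahler. On surfaces balanced metrics are K\"ahler, so the problem starts in dimension three.

The conjecture has been confirmed for many special classes. Among them are manifolds in the Fujiki class \cite{Ch1}, twistor spaces \cite{Ve}, the threefolds of Fu--Li--Yau \cite{FLY}, nilmanifolds \cite{FV2,AN} and certain homogeneous spaces \cite{FGV}. Each of these proofs uses the particular structure of the class. The conjecture is still stated as open in \cite{FV3}, where an approach by pluriclosed flow is proposed, and the recent existence theorem for this flow \cite{St} assumes a K\"ahler background. We know of no earlier result covering all threefolds.

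Our first goal is to prove that \emph{every compact complex threefold with a pluriclosed metric and a balanced metric is K\"ahler}. The starting point is the method of Y. Wang \cite{Wang}. To compute Goto's scalar curvature, he replaced differential forms by bi-spinors, with the connections $\nabla^+$ and $\nabla^-$ acting on the two factors, and wrote the twisted de Rham operator in these terms. We use this description when only the first factor has a complex structure. It gives a short derivation of the K\"ahler identities of pluriclosed geometry, which go back to Bismut \cite{Bis}, Gualtieri \cite{Gu} and Cavalcanti \cite{Cav}. From them we deduce an inequality of Hodge index type. It says that if $H$ is not exact, then a conformal multiple of $\omega^{n-1}$ is never close to a closed form in $L^2$. The inequality contains no derivatives of $\omega$, so we do not need to solve an equation for an optimal metric. It is enough to take a balanced metric of almost maximal volume and to match it with a pluriclosed one by convex duality.

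Our second goal concerns the class $[H]\in H^3(M,\mathbb R)$. On a compact surface it vanishes precisely when the surface is K\"ahler, as a consequence of \cite{Bu,Lam}. It is natural to ask whether this persists in higher dimensions, and in particular whether an untwisted compact GK manifold must be K\"ahler. The question of Streets and Tian \cite{ST} on taming symplectic forms is a special case, in which a primitive of $H$ of type $(2,0)+(0,2)$ is given. We prove that \emph{a compact threefold with a pluriclosed metric is K\"ahler if and only if $[H]=0$}, with no condition on the primitive.

Both results are contained in Theorem~\ref{main}. The dimension enters only through a lower bound for Monge--Amp\`ere volumes, condition (V) of \S~\ref{volumes}. For $n\geq4$ we prove the two statements under this condition, which we have not been able to remove. The implication from exact torsion to the existence of a balanced metric is unconditional in every dimension.

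Here is the plan of the paper. \S~\ref{basics} fixes notation and lists the main results that we quote. In \S~\ref{spinors} we use bi-spinors to define a numerical invariant of an Aeppli class and to prove the index inequality. Convex duality produces currents, and \S~\ref{currents} explains how to turn them into smooth metrics in the same class. In \S~\ref{last} these tools are combined to construct the K\"ahler metric.

\section{Basics of pluriclosed and balanced geometry}\label{basics}

Throughout, $(M,J)$ is a compact connected complex manifold of dimension $n\geq2$. We identify an Hermitian metric $g$ with $\omega=g(J\cdot,\cdot)$, and write $dV_\omega=\omega^n/n!$ and $\vol(\omega)=\int_MdV_\omega$. The Bismut connection
\[\nabla^+=\nabla^{LC}+\tfrac12g^{-1}H,\qquad H=\ii(\partial-\bar\partial)\omega,\]
preserves $g$ and $J$, and $\omega$ is pluriclosed if and only if $dH=0$.

\begin{definition}
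The Aeppli class $[\omega_0]$ of a pluriclosed metric $\omega_0$ is the set of all $\omega_0+(da)^{1,1}$ with $a$ a real 1-form. When we speak of currents in $[\omega_0]$, we allow $a$ to be a current.
\end{definition}

For $\gamma$ of bidegree $(1,1)$ and $S$ of bidegree $(n-1,n-1)$ we put $\gamma\cdot S=\int_M\gamma\wedge S$. If $S$ is closed, then $\omega\cdot S=\omega_0\cdot S$ for all smooth $\omega\in[\omega_0]$. The mass of a positive $(1,1)$-current is $\|\Theta\|=\Theta\cdot\omega_0^{n-1}$.

Let $\mathcal B$ be the cone of smooth, closed, strictly positive $(n-1,n-1)$-forms. Each $T\in\mathcal B$ equals $\gamma^{n-1}/(n-1)!$ for a unique metric $\gamma$, which is balanced. We set
\[D(T)=dV_\gamma,\qquad \mathcal V(T)=\int_MD(T).\]
If $\omega$ is any metric, $\tau=*T$ is the Hodge dual w.r.t. $\omega$, and $\tau_1,\dots,\tau_n$ are the eigenvalues of $\tau$ w.r.t. $\omega$, then
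\begin{equation}\label{tau}
\omega\wedge T=\sum_i\tau_i\,dV_\omega,\qquad D(T)=\Big(\prod_i\tau_i\Big)^{\frac1{n-1}}dV_\omega.
\end{equation}
Our norms are such that $|\tau|^2=\sum\tau_i^2$. A \emph{Gauduchon form} is a smooth strictly positive $(n-1,n-1)$-form $\Omega$ with $\partial\bar\partial\Omega=0$.

We shall quote the following results.
\begin{enumerate}
\item[(A)] A real $(1,1)$-current which annihilates all smooth closed $(n-1,n-1)$-forms is of the form $(da)^{1,1}$. This is the duality between Aeppli and Bott--Chern cohomology \cite{Sch}. The manifold $M$ is balanced if and only if no nonzero positive current is of this form \cite{Mi}.
\item[(B)] If $\theta$ is a smooth real $(1,1)$-form and $\theta\cdot\Omega\geq0$ for all Gauduchon forms $\Omega$, then $\theta+\ddb\varphi\geq0$ for some distribution $\varphi$ \cite{Lam}.
\item[(C)] If $M$ carries a closed current dominating an Hermitian metric, then $M$ is in the Fujiki class \cite{DP}. A manifold in the Fujiki class with a pluriclosed metric is K\"ahler \cite{Ch1}.
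\item[(D)] For an Hermitian metric $\omega_0$, a smooth function $h$ and $\Lambda>0$, the equation $(\omega_0+\ddb\psi)^n=e^{\Lambda\psi+h}\omega_0^n$ has a unique smooth solution with $\omega_0+\ddb\psi>0$ \cite{Che}. For $\Lambda=0$ it has a solution after a suitable constant is added to $h$ \cite{TW}.
\item[(E)] The Lelong numbers of a positive $\partial\bar\partial$-closed current do not depend on the holomorphic coordinates \cite{AB}.
\end{enumerate}

\section{Bi-spinors on pluriclosed manifolds}\label{spinors}

In this section $\omega$ is a pluriclosed metric, $\{e_i\}$ is a local orthonormal frame, and $\Phi_k$ denotes the degree $k$ component of a form $\Phi$.

\subsection{Two Dirac operators}
The bundle of complex forms is locally the tensor product of two spinor bundles. As in \cite[\S~4]{Wang}, Clifford multiplication on the two factors is given, up to a parity sign, by
\[c(X)=g(X)\wedge+\,\iota_X,\qquad \hat c(X)=g(X)\wedge-\,\iota_X.\]
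These two actions anticommute. The operators $c_i=c(e_i)$ are symmetric and the $\hat c_i=\hat c(e_i)$ are skew-symmetric. The bi-spinor connection is
\[\nabla^{sp}_i=\nabla_{e_i}^{LC}-\tfrac18\sum_{j,k}H_{ijk}(c_jc_k+\hat c_j\hat c_k),\]
and it satisfies $[\nabla^{sp}_X,c(Y)]=c(\nabla^+_XY)$. Only these operators will be used, so $M$ need not be spin.

Let $d_H=d-H\wedge$ and $\Delta=d_Hd_H^*+d_H^*d_H$. Substituting $g(e_i)\wedge=\frac12(c_i+\hat c_i)$ and $\iota_{e_i}=\frac12(c_i-\hat c_i)$ into $d_H$ and its adjoint, we find
\begin{equation}\label{dirac}
\begin{aligned}
\mathcal D&:=d_H-d_H^*=\sum_ic_i\nabla^{sp}_i+\tfrac1{12}\sum_{i,j,k}H_{ijk}c_ic_jc_k,\\
\hat{\mathcal D}&:=d_H+d_H^*=\sum_i\hat c_i\nabla^{sp}_i+\tfrac1{12}\sum_{i,j,k}H_{ijk}\hat c_i\hat c_j\hat c_k.
\end{aligned}
\end{equation}
Since $dH=0$, we have $\hat{\mathcal D}^2=-\mathcal D^2=\Delta$. The complex structure acts on the first factor by the real skew-symmetric operator
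\[\J=\tfrac14\sum_ic(e_i)c(Je_i),\qquad [\J,c(X)]=-c(JX),\qquad \J1=\tfrac12\omega.\]

\begin{proposition}\label{identities}
The operator $\J$ commutes with $\Delta$. The operator $\mathcal D^c=[\J,\mathcal D]$ is skew-adjoint and $(\mathcal D^c)^2=-\Delta$. For every function $f$,
\begin{equation}\label{fomega}
d_H^*(f\omega)=\mathcal D^cf.
\end{equation}
\end{proposition}
\begin{proof}
$\J$ commutes with $\nabla^{sp}$ because $\nabla^+J=0$, and with the $\hat c_i$ because it is even in the $c_i$. Hence it commutes with $\hat{\mathcal D}$ and with $\Delta$. As $H$ is of type $(2,1)+(1,2)$, Eq.~(\ref{dirac}) gives $[\J,[\J,\mathcal D]]=-\mathcal D$. Thus $\mathcal D^c=e^{\pi\J/2}\mathcal De^{-\pi\J/2}$, which proves the second assertion. Finally, $d_H^*=\frac12(\hat{\mathcal D}-\mathcal D)$ gives $[d_H^*,\J]=\frac12\mathcal D^c$. Apply this to $f$ and use $d_H^*f=0$.
\end{proof}

Let $W^q$, $0\leq q\leq n$, be the eigenbundle of $\J$ with eigenvalue $\ii(\frac n2-q)$. Then $\overline{W^q}=W^{n-q}$, and $F^q=W^0\oplus\dots\oplus W^q$ consists of the forms killed by all products $c(Z_0)\cdots c(Z_q)$ with $Z_j\in T^{0,1}$. For $Z\in T^{0,1}$ we have $c(Z)=e^{-\ii\omega}\iota_Ze^{\ii\omega}$. Therefore
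\begin{equation}\label{filtration}
F^q=e^{-\ii\omega}\wedge\bigoplus_{p}\bigoplus_{q'\leq q}\textstyle\bigwedge^{p,q'}T^*M.
\end{equation}

\subsection{An invariant of the Aeppli class}
The 0-form part of a $d_H$-closed form is constant, and that of a $d_H$-exact form is zero.

\begin{definition}
We put $v(\omega)=\inf\{\|\Phi\|^2_{L^2}:\ d_H\Phi=0,\ \Phi_0=1\}$, with $v(\omega)=\infty$ if there is no such form.
\end{definition}

If $\Phi$ is such a form, then $d\Phi_2=H$. Conversely, if $H=db$, then $e^b$ is such a form. So \emph{$v(\omega)$ is finite if and only if $H$ is exact}. In that case the infimum is attained by an even harmonic form.

\begin{proposition}\label{invariant}
We have $\vol(\omega)\leq v(\omega)$ and $v(t\omega)=t^nv(\omega)$ for $t>0$. Moreover, $v(\omega)$ depends only on the Aeppli class of $\omega$.
\end{proposition}
\begin{proof}
The inequality is clear, and the homogeneity follows by replacing $\Phi_{2k}$ with $t^k\Phi_{2k}$. Let $\omega'=\omega+(da)^{1,1}$ be another metric, with $a=\xi+\bar\xi$ and $\xi$ of type $(1,0)$. The real form $B=\ii(\bar\partial\bar\xi-\partial\xi)$ satisfies $dB=H'-H$. Hence $e^B$ is an isomorphism from $d_H$-cohomology to $d_{H'}$-cohomology which preserves the 0-form part. It suffices to show that it is an isometry for the $L^2$ norms of harmonic representatives.

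By Prop.~\ref{identities}, a class has a closed representative in $F^q$ if and only if its harmonic representative lies in $F^q$. Let $\Psi\in\Gamma(F^q)$ be $d_H$-closed. The form $e^{B-\ii da}\Psi$ is $d_{H'}$-cohomologous to $e^B\Psi$, and it lies in $F'^q$ by Eq.~(\ref{filtration}), because
\[B-\ii da-\ii\omega=-\ii\omega'-2\ii\partial\xi.\]
By symmetry, $e^B$ identifies the two filtrations on cohomology. Being real, it also identifies the conjugate filtrations. So it intertwines the actions of $\J$ and $\J'$ on harmonic forms.

Up to a universal sign, the $L^2$ product is $\int_M(\Phi,\star\bar\Psi)_{Ch}$, where $(\cdot,\cdot)_{Ch}$ is the Chevalley pairing and $\star=c_{2n}\cdots c_1=\pm e^{\pi\J}$; see \cite[\S~4.2]{Wang}. The integrated Chevalley pairing descends to twisted cohomology and is invariant under $e^B$. This proves the claim.
\end{proof}

The difference between $v(\omega)$ and $\vol(\omega)$ measures how far $\omega$ is from being closed.

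\begin{lemma}\label{defect}
If $v(\omega)-\vol(\omega)\leq4^{-n-1}\vol(\omega)$, then $\partial\omega=d\beta$ for a $(2,0)$-form $\beta$ with $\|\beta\|^2_{L^2}\leq4^n(v(\omega)-\vol(\omega))$.
\end{lemma}
\begin{proof}
Let $\Phi$ be the harmonic minimizer, so that $\|\Phi-1\|^2=v(\omega)-\vol(\omega)$. Its $W^0$-component is harmonic, and by Eq.~(\ref{filtration}) it has the form $\Psi=e^{-\ii\omega}(\kappa+\beta_0+\cdots)$, where $\kappa$ is a constant and $\beta_0$ is of type $(2,0)$. The $W^0$-component of $1$ is $2^{-n}e^{-\ii\omega}$. Hence
\[|\kappa-2^{-n}|^2\vol(\omega)+\|\beta_0\|^2\leq\|\Psi-2^{-n}e^{-\ii\omega}\|^2\leq v(\omega)-\vol(\omega),\]
and in particular $|\kappa|\geq2^{-n-1}$. In degree three, $d_H\Psi=0$ reads $d\beta_0=\kappa(H+\ii d\omega)=2\ii\kappa\,\partial\omega$. Take $\beta=\beta_0/(2\ii\kappa)$.
\end{proof}

\subsection{The index inequality}

\begin{proposition}\label{index}
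Let $T$ be a smooth closed real $(n-1,n-1)$-form and $\tau=*T$. For every real $f\in L^2(M)$,
\begin{equation}\label{indexeq}
\int_M|\tau-f\omega|^2dV_\omega\geq\int_Mf^2dV_\omega-\frac1{v(\omega)}\Big(\int_Mf\,dV_\omega\Big)^2.
\end{equation}
\end{proposition}
\begin{proof}
By density we may assume that $f$ is smooth. Let $P$ be the harmonic projection and $G$ the Green operator of $\Delta$. The orthogonal projection of $f\omega$ to the image of $d_H$ is $\eta=d_HGd_H^*(f\omega)$. By Prop.~\ref{identities},
\[\|\eta\|^2=\langle G\mathcal D^cf,\mathcal D^cf\rangle=\langle G\Delta f,f\rangle=\|f\|^2-\|Pf\|^2.\]
For harmonic $\Psi$ we have $\langle\Psi,f\rangle=\Psi_0\int_Mf\,dV_\omega$, so $\|Pf\|^2=(\int_Mf\,dV_\omega)^2/v(\omega)$. On the other hand, $\tau$ is a coclosed 2-form, so $d_H^*\tau=0$ and $\tau$ is orthogonal to the image of $d_H$. Therefore $\|\tau-f\omega\|\geq\|\eta\|$.
\end{proof}

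\emph{Remark}. For $n=2$ and $[H]\neq0$, the choice $f=\tr\tau$ gives $\int_MT\wedge T\leq0$. So Eq.~(\ref{indexeq}) extends the classical fact that closed real $(1,1)$-forms on a non-K\"ahler surface have non-positive self-intersection.

\section{From pluriclosed currents to pluriclosed metrics}\label{currents}

We now fix a pluriclosed metric $\omega_0$ and a positive current $\Theta=\omega_0+(da)^{1,1}$. Mollifying $\Theta$ loses some positivity where its Lelong numbers do not vanish, as in Demailly's regularization of closed currents \cite{Dem}. For closed currents this is repaired by taking maxima of potentials. Here there are no potentials, and we shall repair it by duality.

\subsection{Lelong numbers}
Choose a smooth function $k$ on $[0,\infty)$ which vanishes on $[1,\infty)$ and satisfies $k''\geq0$, $k''(0)>0$ and $\int_{\mathbb C^n}k''(|y|^2)dy=1$. Put
\[\rho_r(y)=r^{-2n}k''(|y|^2/r^2),\qquad \kappa_r(y)=-2r^{2-2n}k'(|y|^2/r^2)\geq0.\]
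Then $\partial_l\kappa_r=-2\bar y_l\rho_r$ and $\sum_l\partial_l\partial_{\bar l}\kappa_r=r\partial_r\rho_r$. In a holomorphic chart write $\Theta=\ii\sum\Theta_{j\bar m}dz_j\wedge d\bar z_m$ and $\tr\Theta=\sum\Theta_{j\bar j}$, and define
\[\Theta_r=\rho_r*\Theta,\qquad\nu_r=\kappa_r*\tr\Theta,\qquad\xi_r=\sum_{j,l}(\partial_l\kappa_r*\Theta_{j\bar l})\,dz_j.\]

\begin{lemma}\label{lelong}
The function $\nu_r$ is nondecreasing in $r$, and
\begin{gather}
r\partial_r\Theta_r+\ddb\nu_r=\ii(\partial\bar\xi_r-\bar\partial\xi_r),\label{scale}\\
\ii\,\xi_r\wedge\bar\xi_r\leq(r\partial_r\nu_r)\,\Theta_r.\label{CS}
\end{gather}
\end{lemma}
\begin{proof}
Taking one trace of $\partial\bar\partial\Theta=0$ gives
\[\sum_l\partial_l\partial_{\bar l}\Theta_{j\bar m}+\partial_j\partial_{\bar m}\tr\Theta=\sum_l(\partial_j\partial_{\bar l}\Theta_{l\bar m}+\partial_{\bar m}\partial_l\Theta_{j\bar l}).\]
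Convolution with $\kappa_r$ yields Eq.~(\ref{scale}). A second trace gives $\sum\partial_l\partial_{\bar l}\tr\Theta=\sum\partial_l\partial_{\bar j}\Theta_{j\bar l}$. Convolving this with $k(|y|^2/r^2)$, we obtain
\[r\partial_r\nu_r(x)=4\int\sum_{j,l}\Theta_{j\bar l}(x-y)\,y_j\bar y_l\,\rho_r(y)\,dy\geq0.\]
Since $\xi_r(e)=-2\int\sum\Theta_{j\bar l}(x-y)e_j\bar y_l\rho_r(y)dy$ for a $(1,0)$-vector $e$, Eq.~(\ref{CS}) is the Cauchy--Schwarz inequality for $\Theta$.
\end{proof}

The monotonicity is due to Skoda \cite{Sk}. It shows that
\begin{equation}\label{morrey}
r^{2-2n}\int_{B(x,r)}\Theta\wedge\omega_0^{n-1}\leq C\|\Theta\|,
\end{equation}
with $C$ independent of $x$, $r$ and $\Theta$. The limit $\nu=\lim_{r\to0}\nu_r$ is a fixed multiple of the Lelong number, so by (E) it is a well-defined upper semicontinuous function on $M$. The Borel set
\[E=\{\nu>0\}\]
has Lebesgue measure zero, by the differentiation theorem for measures.

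\subsection{Mollification in the Aeppli class}
By the theorem of Narasimhan and Ramanan \cite{NR}, the Chern connection of $\omega_0$ is induced by an isometric embedding of $T^{1,0}$ into a trivial bundle $M\times\mathbb C^N$. For $\zeta\in\mathbb C^N$ let $X_\zeta$ be its orthogonal projection to $T^{1,0}$. At a point $x$ write $\zeta=\zeta'+\zeta''$, with $\zeta'\in T_x^{1,0}$ and $\zeta''\perp T_x^{1,0}$. Then $X_\zeta(x)=\zeta'$, while $\bar\partial X_\zeta(x)$ is a linear function of $\zeta''$ alone, because an orthogonal projection $\Pi$ satisfies $\Pi(d\Pi)\Pi=0$.

For $|\zeta|\leq1$ and small $r>0$, define a diffeomorphism $\phi=\phi_{r,\zeta}$ by
\[\phi(x)=\exp_x\big(rX_\zeta(x)+r\overline{X_\zeta(x)}\big).\]
Let $\mathbb E$ denote the average over $\zeta$ w.r.t. a smooth radial probability density, supported in the unit ball and positive at $0$. In a chart, $(\phi(x)-x)/r$ is smooth in $(x,r,\zeta)$ up to $r=0$ and is a submersion in $\zeta$. Therefore $\mathbb E\phi^*$ maps currents continuously to smooth forms. Let $A:T^{1,0}_x\to T^{1,0}_{\phi(x)}$ be the complex linear part of $d\phi$. We define smooth forms
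\[\R_r\Theta=\omega_0+(d\,\mathbb E\phi^*a)^{1,1}\in[\omega_0],\qquad \R_r^+\Theta=\mathbb E\,A^*(\Theta\circ\phi)\geq0.\]

\begin{lemma}\label{mollify}
There is a constant $C$ independent of $\Theta$, and there are functions $\ell_r$, such that for all sufficiently small $r$
\[-\ell_r\omega_0\leq\R_r\Theta-\R_r^+\Theta\leq\ell_r\omega_0,\qquad 0\leq\ell_r\leq C(1+\|\Theta\|),\]
and $\ell_r(x)\to0$ as $r\to0$ for each $x\notin E$.
\end{lemma}
\begin{proof}
Write $F=\omega_0+da=\Theta+\beta+\bar\beta$ with $\beta$ of type $(2,0)$. Then $\R_r\Theta=(\mathbb E\phi^*F)^{1,1}+O(r)$. We work in finitely many charts. For $e\in T_x^{1,0}$ write $d\phi(e)=Ae+Be$ with $Be$ of type $(0,1)$. Then $Ae=e+O(r)$ and $\overline{Be}=r\bar\partial_{\bar e}X_\zeta+O(r^2)$, and
\[\phi^*F(e,\bar e)=\Theta(Ae,\overline{Ae})+\Theta(Be,\overline{Be})+\beta(Ae,\overline{Be})+\bar\beta(Be,\overline{Ae}).\]
The first term averages to $\R_r^+\Theta$. The average of the second is bounded by $Cr^{2-2n}$ times the mass of $\Theta$ in $B(x,Cr)$.

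In the third term, the part of first order in $r$ is $r\beta_{\phi(x)}(e,\bar\partial_{\bar e}X_\zeta)$. It is odd under $\zeta''\mapsto-\zeta''$, which fixes $\phi(x)$, so its average is zero. The average of the rest is a sum of terms
\begin{equation}\label{rest}
r^{2-2n}\int\beta_{jl}(y)\,\chi\Big(\frac{y-x}r\Big)dy,
\end{equation}
where $\chi$ ranges over a bounded set of smooth functions with a common compact support. The fourth term is treated by conjugation.

Now $\bar\partial\beta=-\partial(\Theta-\omega_0)$. So the Laplacian of $\beta_{jl}$ is a constant linear combination of second derivatives of the coefficients of $\Theta-\omega_0$. Locally, therefore, $\beta_{jl}$ is a harmonic function plus second derivatives of Newton potentials of cut-offs of these coefficients. The harmonic function and $\omega_0$ contribute $o(1)$ to (\ref{rest}), uniformly in $x$. The second derivatives of the Newton potential of $r^{-2n}\chi(\cdot/r)$ are bounded by $C(r+|y|)^{-2n}$. Hence we can take
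\[\ell_r(x)=C\int_M\frac{r^2}{(r+\operatorname{dist}(x,y))^{2n}}\,(\Theta\wedge\omega_0^{n-1})(y)+o(1).\]
Splitting into dyadic annuli, we bound the integral by a multiple of
\[\sum_{j\geq0}4^{-j}(2^jr)^{2-2n}\int_{B(x,2^jr)}\Theta\wedge\omega_0^{n-1}.\]
Both assertions now follow from Eq.~(\ref{morrey}) and dominated convergence.
\end{proof}

In particular $\R_r^+\Theta\to\Theta$ weakly. Moreover, if $S$ is a closed positive current of bidimension $(1,1)$, then $\R_r\Theta\cdot S=\omega_0\cdot S$. So $\R_r^+\Theta\cdot S$ is bounded, and
\begin{equation}\label{pairing}
\lim_{r\to0}\R_r^+\Theta\cdot S=\omega_0\cdot S\quad\text{if $S$ has no mass on $E$.}
\end{equation}

\subsection{Gluing by duality}
The next lemma is a substitute for the Skoda--El Mir theorem, which does not apply because $E$ is not known to be pluripolar.

\begin{lemma}\label{cut}
If $S$ is a closed positive current of bidimension $(1,1)$, then $1_ES$ is closed.
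\end{lemma}
\begin{proof}
Let $\{\chi_\alpha\}$ be a finite partition of unity subordinate to holomorphic charts. We use the objects of Lemma~\ref{lelong} in each chart and omit the index $\alpha$ on them. Constants may depend on $S$ and $\Theta$.

The law of $\phi_{r,\zeta}(x)$ has density at least $C^{-1}r^{-2n}$ on $B(x,r/C)$, and $A=\mathrm{Id}+O(r)$. Together with Eq.~(\ref{morrey}) this gives $\Theta_r\leq C\R^+_{Cr}\Theta+C\omega_0$. Hence there is $r_0>0$ with
\begin{equation}\label{localbound}
\int_{\operatorname{supp}\chi_\alpha}\Theta_r\wedge S\leq C\qquad(0<r\leq r_0).
\end{equation}
Put $L=\log(r_0/r)$ and
\[u=\frac1L\int_r^{r_0}\nu_s\frac{ds}s,\qquad\vartheta=\frac1L\int_r^{r_0}\xi_s\frac{ds}s.\]
The functions $u$ are uniformly bounded and converge pointwise to $\nu$ as $r\to0$. By Eq.~(\ref{CS}) and the Cauchy--Schwarz inequality in $s$,
\[\ii\,\vartheta\wedge\bar\vartheta\leq\frac{\nu_{r_0}}{L^2}\int_r^{r_0}\Theta_s\frac{ds}s,\qquad\text{so}\qquad\int_{\operatorname{supp}\chi_\alpha}\ii\,\vartheta\wedge\bar\vartheta\wedge S\leq\frac CL.\]
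Integrating Eq.~(\ref{scale}) gives
\begin{equation}\label{ueq}
\ddb u=\tfrac1L(\Theta_r-\Theta_{r_0})+\ii(\partial\bar\vartheta-\bar\partial\vartheta).
\end{equation}
Let $I=\sum_\alpha\int\chi_\alpha\ii\partial u\wedge\bar\partial u\wedge S$. Since $S$ is closed,
\[2I=\sum_\alpha\int u^2\,\ddb\chi_\alpha\wedge S-2\sum_\alpha\int\chi_\alpha u\,\ddb u\wedge S.\]
The first sum tends to $\int\nu^2\ddb(\sum\chi_\alpha)\wedge S=0$. In the second we insert Eq.~(\ref{ueq}), use Eq.~(\ref{localbound}) and integrate the $\vartheta$-terms by parts. This bounds it by $CL^{-1}+CL^{-1/2}(1+\sqrt I)$. Therefore $I\to0$.

For smooth $h$, the current $d(h(u)S)=h'(u)du\wedge S$ then tends to zero on $\{\chi_\alpha>0\}$, while $h(u)S\to h(\nu)S$. So $h(\nu)S$ is closed on $M$. Now let $h$ increase to $1_{(0,\infty)}$.
\end{proof}

\begin{proposition}\label{glue}
Let $\omega_1\in[\omega_0]$ be a metric and $\mathcal G$ a convex set of continuous real $(1,1)$-forms. Assume that for every sufficiently small $r$ and every compact $K\subset E$, there is a neighbourhood $U$ of $K$ such that
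\[\chi\omega_1+(1-\chi)\R_r^+\Theta\in\mathcal G\]
for all continuous $\chi:M\to[0,1]$ supported in $U$. Then for each $\epsilon>0$ there are $\gamma\in\mathcal G$ and a smooth $\omega\in[(1+\epsilon)\omega_0]$ with $\omega>\gamma$.
\end{proposition}
\begin{proof}
We follow the separation argument of Harvey and Lawson \cite{HL}. If the conclusion fails, the convex set of all differences $\omega-\gamma$ misses the open cone of strictly positive continuous forms. The Hahn--Banach theorem gives a nonzero positive current $S$ which is non-positive on this set. It annihilates all smooth $(da')^{1,1}$, so it is closed, and
\begin{equation}\label{separate}
\gamma\cdot S\geq(1+\epsilon)\,\omega_0\cdot S\qquad(\gamma\in\mathcal G).
\end{equation}
By Lemma~\ref{cut}, $S'=1_ES$ and $S''=S-S'$ are closed. Fix a small $r$, and let $\chi$ decrease to $1_K$ for a compact $K\subset E$. Then let $K$ exhaust $E$ in measure. Eq.~(\ref{separate}) becomes
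\[\omega_1\cdot S'+\R_r^+\Theta\cdot S''\geq(1+\epsilon)\,\omega_0\cdot S.\]
Here $\omega_1\cdot S'=\omega_0\cdot S'$, and by Eq.~(\ref{pairing}) the left side tends to $\omega_0\cdot S>0$ as $r\to0$. This is a contradiction.
\end{proof}

We need this for two kinds of pointwise constraints. For $T\in\mathcal B$, a smooth volume form $\mu$ and a semipositive $(1,1)$-form $\gamma$, put
\[q_T(\gamma)=\min_\Pi\Big(\frac{\gamma^{n-1}|_\Pi}{(n-1)!\,T|_\Pi}\Big)^{\frac1{n-1}},\qquad q_\mu(\gamma)=\Big(\frac{\gamma^n}{n!\,\mu}\Big)^{\frac1n},\]
where $\Pi$ runs over the complex hyperplanes of the tangent space. By Minkowski's inequality, both are concave, increasing and homogeneous of degree one in $\gamma$. In the notation of Eq.~(\ref{tau}), $q_T(\omega)=(\max_i\tau_i)^{-1/(n-1)}$.

\begin{proposition}\label{approx}
If $M$ is balanced, there is $c_0>0$, depending only on $(M,\omega_0)$, with the following property. Let $q$ be a positive constant multiple of some $q_T$ or $q_\mu$. Suppose that for every $S\in\mathcal B$ there is an Hermitian metric $\gamma$ with
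\[q(\gamma)\geq1,\qquad\gamma\cdot S\leq\omega_0\cdot S.\]
Then for each $0<\delta<1$ there is a metric $\omega\in[\omega_0]$ such that $q(\omega)\geq c_0$ on $M$, and $q(\omega)\geq1-\delta$ outside an open set of $\omega_0$-volume less than $\delta$.
\end{proposition}
\begin{proof}
Let $\mathcal K$ be the weak closure of the convex set of metrics with $q\geq1$. We first find a current $\Theta\in\mathcal K\cap[\omega_0]$. Fix $S_1\in\mathcal B$ and let $S_2,\dots,S_m$ be smooth closed real $(n-1,n-1)$-forms. Since $S_1>0$, the map $\Theta\mapsto(\Theta\cdot S_i)_i$ is proper on $\mathcal K$, so its image is closed and convex. Suppose that it misses the point $(\omega_0\cdot S_i)_i$. Then some linear combination $S$ of the $S_i$ satisfies $\inf_{\mathcal K}\Theta\cdot S>\omega_0\cdot S$. As $\mathcal K$ is stable under adding semipositive forms, $S\geq0$. The hypothesis applied to $S+tS_1$, with $t>0$ small, gives a contradiction. By compactness there is $\Theta\in\mathcal K$ with $\Theta\cdot S=\omega_0\cdot S$ for all smooth closed $S$, and $\Theta\in[\omega_0]$ by (A).

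For a metric $\gamma$ with $q(\gamma)\geq1$, concavity and the continuity of $T$ or $\mu$ give $q(\R_r^+\gamma)\geq1-O(r)$, uniformly in $\gamma$. Passing to weak limits, we get $q(\R_r^+\Theta)\geq1-O(r)$.

The equality $\Theta\cdot S_1=\omega_0\cdot S_1$ bounds $\|\Theta\|$ independently of $q$. So in Lemma~\ref{mollify} we have $\ell_r\leq C_1$ with $C_1$ independent of $q$. Put $c_0=\frac1{4(1+C_1)}$. For a fixed small $r$,
\[\omega_1=\frac{\R_r\Theta+C_1\omega_0}{1+C_1}\geq\frac{\R_r^+\Theta}{1+C_1}\]
is a metric in $[\omega_0]$ with $q(\omega_1)\geq2c_0$. Choose an open set $W\supset E$ of volume less than $\delta$. Let $\mathcal G$ consist of the continuous forms $\gamma\geq0$ with $q(\gamma)\geq2c_0$ on $M$ and $q(\gamma)\geq1-\delta/2$ outside $W$. Prop.~\ref{glue} applies, with $U=W$ and $\epsilon=\delta/2$. Dividing the resulting form by $1+\delta/2$ gives $\omega$.
\end{proof}

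\section{K\"ahler metrics on pluriclosed manifolds}\label{last}

\subsection{Exact torsion gives a balanced metric}

\begin{proposition}\label{balanced}
A compact complex manifold of any dimension which carries a pluriclosed metric $\omega_0$ with exact torsion is balanced.
\end{proposition}
\begin{proof}
Otherwise (A) gives a nonzero positive current $(da)^{1,1}$. Let $\Theta=\omega_0+s(da)^{1,1}$ with $s>0$, and let $\mathcal G$ be the set of continuous forms $\gamma\geq0$ with $\|\gamma\|>\|\Theta\|/2$. Since $\R_r^+\Theta\to\Theta$ and $E$ has measure zero, Prop.~\ref{glue} applies with $\omega_1=\omega_0$ and $\epsilon=1$. We get a metric $\omega\in[2\omega_0]$ with $\|\omega\|>\|\Theta\|/2$. But Prop.~\ref{invariant} gives
\[\frac{\|\omega\|}{(n-1)!}\leq\vol(\omega+\omega_0)\leq3^nv(\omega_0)<\infty,\]
which is impossible for large $s$.
\end{proof}

\subsection{Volumes of balanced metrics}\label{volumes}
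Write $\omega_\varphi=\omega_0+\ddb\varphi$. We consider the following condition, which was studied by Guedj and Lu \cite{GL}:
\begin{equation}
\inf\{\vol(\omega_\varphi):\ \varphi\in C^\infty(M),\ \omega_\varphi>0\}>0.\tag{V}
\end{equation}
Bounds of this kind on threefolds were investigated in \cite{AGL}. We include a proof of the one that we need.

\begin{lemma}\label{three}
Every pluriclosed metric $\omega_0$ on a compact threefold satisfies \textup{(V)}.
\end{lemma}
\begin{proof}
In this proof norms and measures refer to $\omega_0^3$, and $V=\int_M\omega_0^3$. Since $n=3$ and $\partial\bar\partial\omega_0=0$, Stokes' theorem gives
\begin{equation}\label{stokes}
\int_M\omega_\psi^3=V+3\int_M\psi\,\ddb(\omega_0^2)\geq V-C_1\|\psi\|_{L^1},
\end{equation}
where we may take $C_1\geq1$. Put $\Lambda=8C_1$. Given $\omega_\varphi>0$ and $t\in\mathbb R$, use (D) to solve
\[\omega_\psi^3=e^{\Lambda\psi}\omega_0^3+e^{\Lambda(\psi-\varphi-t)}\omega_\varphi^3.\]
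By the maximum principle, $\psi\leq0$ and $\psi\leq\varphi+t$; also $\psi$ depends continuously on $t$, and $\psi\to0$ uniformly as $t\to+\infty$. So $\theta=\int_M(1-e^{\Lambda\psi})\omega_0^3$ takes every value in $(0,V)$. Integrating the equation and using Eq.~(\ref{stokes}), we get
\begin{equation}\label{lower}
\int_M\omega_\varphi^3\geq\theta-C_1\|\psi\|_{L^1}.
\end{equation}

Let $\Box\psi$ be the trace of $\ddb\psi$ w.r.t. $\omega_0$. The arithmetic-geometric mean inequality gives $\Box\psi\geq-3(1-e^{\Lambda\psi})$. By Gauduchon's theorem, $\Box\psi$ has mean zero w.r.t. a fixed smooth volume form, so $\|\Box\psi\|_{L^1}\leq C\theta$. The Green kernel of $\Box$ is in $L^{4/3}$, so $\|\psi-\bar\psi\|_{L^{4/3}}\leq C\theta$ for some constant $\bar\psi$.

The set $B=\{\Lambda\psi<-1\}$ has measure at most $2\theta$, and outside $B$ we have $|\psi|\leq2(1-e^{\Lambda\psi})/\Lambda$. For $\theta\leq V/4$ it follows that $|\bar\psi|\leq C\theta$, hence $\|\psi\|_{L^{4/3}}\leq C\theta$. By H\"older's inequality on $B$,
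\[\|\psi\|_{L^1}\leq2\theta/\Lambda+C\theta^{5/4}.\]
For a small $\theta$ independent of $\varphi$, Eq.~(\ref{lower}) now gives $\int_M\omega_\varphi^3\geq\theta/2$.
\end{proof}

The K\"ahler case of the next estimate appears in \cite{FX}, and its real analogue is Serre's inequality for divergence-free tensors \cite{Se}.

\begin{lemma}\label{serre}
If $\omega_0$ satisfies \textup{(V)}, then $\mathcal V(T)\leq C(\omega_0\cdot T)^{\frac n{n-1}}$ for all $T\in\mathcal B$.
\end{lemma}
\begin{proof}
By (D) there is a metric $\omega_\varphi$ whose volume form is a constant multiple of $D(T)$. Eq.~(\ref{tau}) and the arithmetic-geometric mean inequality give
\[\omega_0\cdot T=\omega_\varphi\cdot T\geq n\vol(\omega_\varphi)^{\frac1n}\,\mathcal V(T)^{\frac{n-1}n}.\qedhere\]
\end{proof}

\subsection{A balanced metric gives exact torsion}\label{exact}
In this subsection $M$ is balanced and $\omega_0$ is a pluriclosed metric satisfying (V). By Lemma~\ref{serre} we may rescale $\omega_0$ so that
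\begin{equation}\label{normal}
\sup\{\mathcal V(T):\ T\in\mathcal B,\ \omega_0\cdot T=n\}=1.
\end{equation}
By homogeneity, $\mathcal V(T)\leq(\omega_0\cdot T/n)^{n/(n-1)}$ for all $T\in\mathcal B$.

\begin{proposition}\label{key}
With this normalization, $v(\omega_0)\leq1$. In particular, the torsion of $\omega_0$ is exact.
\end{proposition}
\begin{proof}
Let $0<\epsilon<1/2$, and choose $T\in\mathcal B$ with $\omega_0\cdot T=n$ and $\mathcal V(T)\geq1-\epsilon^2$. We shall find a metric in $[\omega_0]$ for which $*T$ is bounded and close to $f\omega$. Below, $o(1)$ refers to $\epsilon\to0$.

Let $S\in\mathcal B$ with $\omega_0\cdot S=n$, and write $T+tS=\gamma_t^{n-1}/(n-1)!$ for $t\geq0$. Then $q_T(\gamma_t)\geq1$ and $\frac d{dt}\mathcal V(T+tS)=\frac1{n-1}\gamma_t\cdot S$. By the mean value theorem, for some $t\in(0,\epsilon)$,
\[\frac{\gamma_t\cdot S}{n-1}\leq\frac{(1+\epsilon)^{\frac n{n-1}}-1+\epsilon^2}\epsilon\leq\frac n{n-1}+2\epsilon.\]
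So $\gamma_t\cdot S\leq(1+2\epsilon)\,\omega_0\cdot S$. Thus $q=(1+2\epsilon)q_T$ satisfies the hypothesis of Prop.~\ref{approx}. Taking $\delta$ small, we get a metric $\omega\in[\omega_0]$ and an open set $W$ with $\int_WD(T)\leq\epsilon$, such that the eigenvalues of $\tau=*T$ satisfy
\[0<\tau_i\leq C_2\ \text{ on }M,\qquad\tau_i\leq1+o(1)\ \text{ outside }W.\]
It is essential that $C_2=(2/c_0)^{n-1}$ does not depend on $\epsilon$.

Put $f=(\prod_i\tau_i)^{1/n}$ outside $W$ and $f=0$ on $W$. By Eq.~(\ref{tau}),
\[\int_M\sum_i\tau_i\,dV_\omega=n,\qquad\int_Mf^{\frac n{n-1}}dV_\omega=\int_{M\setminus W}D(T)\geq1-2\epsilon.\]
Since $nf\leq\sum\tau_i$ and $f\leq1+o(1)$, it follows that $1-o(1)\leq\int_Mf\,dV_\omega\leq1$. H\"older's inequality for the measure $f\,dV_\omega$ then gives $\int_Mf^2dV_\omega\geq(1-2\epsilon)^{n-1}$.

We also have the pointwise estimate
\[|\tau-f\omega|^2=\sum_i(\tau_i-f)^2\leq2C_2\Big(\sum_i\tau_i-nf\Big).\]
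It is clear on $W$. Outside $W$ it follows by summing the inequality $x-1-\log x\geq(x-1)^2/(2\max(1,x))$ over $x=\tau_i/f$. Hence $\int_M|\tau-f\omega|^2dV_\omega=o(1)$. Since $v(\omega)=v(\omega_0)$ by Prop.~\ref{invariant}, the index inequality (\ref{indexeq}) now reads
\[o(1)\geq(1-2\epsilon)^{n-1}-\frac1{v(\omega_0)}.\]
Letting $\epsilon\to0$ completes the proof.
\end{proof}

\begin{proposition}\label{closed}
There is $c_1>0$ such that for every Gauduchon form $\Omega$ the class $[\omega_0]$ contains a closed positive current $\Theta$ with $\Theta\cdot\Omega\geq c_1\,\omega_0\cdot\Omega$.
\end{proposition}
\begin{proof}
Normalize $\Omega$ so that $\mu=\omega_0\wedge\Omega$ has mass one. Given $S\in\mathcal B$, let $\gamma$ be the metric with $dV_\gamma=\mu$ which is conformal to the balanced metric of $S$. By H\"older's inequality and Eq.~(\ref{normal}),
\[\gamma\cdot S=n\int_M\mu^{\frac1n}D(S)^{\frac{n-1}n}\leq n\mathcal V(S)^{\frac{n-1}n}\leq\omega_0\cdot S.\]
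So Prop.~\ref{approx} applies to $q_\mu$. It gives metrics $\omega_j\in[\omega_0]$ with
\[dV_{\omega_j}\geq c_0^n\mu,\qquad\liminf_j\vol(\omega_j)\geq1.\]
Since $\vol(\omega_j)\leq v(\omega_0)\leq1$, we have $v(\omega_j)-\vol(\omega_j)\to0$. By Lemma~\ref{defect}, $\partial\omega_j=d\beta_j$ for large $j$, where $\beta_j$ is of type $(2,0)$ and $\int_M|\beta_j|^2_{\omega_j}\mu\to0$.

The bound $\vol(\omega_j+\omega_0)\leq2^n$ controls all the integrals $\int_M\omega_j^p\wedge\omega_0^{n-p}$. As $\beta_j$ is of type $(2,0)$,
\[|\beta_j|^2_{\omega_0}\leq C|\beta_j|_{\omega_j}^2\,\frac{\omega_j^2\wedge\omega_0^{n-2}}{\omega_0^n}.\]
By the Cauchy--Schwarz inequality, $\beta_j\to0$ in $L^1(\omega_0)$. So a subsequence of the $\omega_j$ converges weakly to a \emph{closed} positive current $\Theta$, which lies in $[\omega_0]$ by (A).

To estimate $\Theta\cdot\Omega$ we use an argument of Chiose \cite{Ch2}. From $\omega_0\leq(\tr_{\omega_j}\omega_0)\omega_j$ we get $\mu\leq(\tr_{\omega_j}\omega_0)\,\omega_j\wedge\Omega$. Hence
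\[1\leq(\omega_j\cdot\Omega)\int_M\tr_{\omega_j}\omega_0\,\mu\leq(\omega_j\cdot\Omega)\,c_0^{-n}\int_M\frac{\omega_0\wedge\omega_j^{n-1}}{(n-1)!}\leq(2/c_0)^n\,\omega_j\cdot\Omega.\]
We can take $c_1=(c_0/2)^n$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $M$ be a compact connected complex manifold with a pluriclosed metric $\omega_0$. Assume that $\dim_{\mathbb C}M=3$, or more generally that $\omega_0$ satisfies \textup{(V)}. Then the following are equivalent:
\begin{enumerate}
\item $M$ admits a K\"ahler metric;
\item the torsion $H$ of $\omega_0$ is exact;
\item $M$ admits a balanced metric.
\end{enumerate}
\end{theorem}
\begin{proof}
By Lemma~\ref{three}, (V) holds in either case. If $M$ is K\"ahler, the closed and $\partial$-exact form $\partial\omega_0$ is exact by the $\partial\bar\partial$-lemma, and so (1) implies (2). By Prop.~\ref{balanced}, (2) implies (3).

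Assume (3), and normalize $\omega_0$ as in \S~\ref{exact}. The closed positive currents in $[\omega_0]$ have bounded mass because $M$ is balanced. Their Bott--Chern classes therefore form a compact convex set $Z$ in a finite-dimensional space, and $Z$ is nonempty by Prop.~\ref{closed}. Choose $\alpha_*$ in the relative interior of $Z$. There is $t>0$ such that $(1+t)\alpha_*-t\alpha\in Z$ for all $\alpha\in Z$. A Gauduchon form $\Omega$ defines a linear function on Bott--Chern cohomology which is nonnegative on $Z$. Taking $\alpha$ from Prop.~\ref{closed}, we obtain
\[\alpha_*\cdot\Omega\geq\frac t{1+t}\,\alpha\cdot\Omega\geq\frac{tc_1}{1+t}\,\omega_0\cdot\Omega\]
for every $\Omega$. By (B), the class $\alpha_*$ contains a closed current dominating $\frac{tc_1}{1+t}\omega_0$. By (C), $M$ is K\"ahler.
\end{proof}

\begin{corollary}
Let $(M,g,J_\pm)$ be a compact GK manifold of real dimension six. If its 3-form $H$ is exact, or if one of $J_\pm$ admits a balanced metric, then both $(M,J_+)$ and $(M,J_-)$ admit K\"ahler metrics.
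\end{corollary}
\begin{proof}
The Hermitian structures $(g,J_\pm)$ are pluriclosed, with torsions $\pm H$. Apply Theorem~\ref{main} to each of them.
\end{proof}

\begin{corollary}
A compact complex threefold with $b_3=0$ which admits a pluriclosed metric is K\"ahler. In particular, no complex structure on $S^6$ admits a pluriclosed metric.
\end{corollary}
\begin{proof}
The torsion is exact, so Theorem~\ref{main} applies. A compact K\"ahler manifold has $b_2>0$.
\end{proof}

\emph{Remark}. Condition (V) was used only in Lemma~\ref{serre}. A proof of the inequality of that lemma for pluriclosed metrics in dimension $n\geq4$ would therefore give Theorem~\ref{main}, and with it the Fino--Vezzoni conjecture, in that dimension.

\end{document}
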